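\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Greg}{G_{\mathrm{reg}}(n,d)}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}

\title{Fast mixing in the hard-core model on random regular graphs\\ at constant fugacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
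\maketitle

\begin{abstract}
We determine the order of the fugacity at which Glauber dynamics for the hard-core model on a random $d$-regular graph slows down. Rapid mixing was known for $\la=O(d^{-1/2})$, a range dictated by the least eigenvalue of the graph. We prove that the relaxation time is at most $4n$ for all $\la\le\la_0$, where $\la_0>0$ does not depend on $d$.

The proof follows a principle of Mikulincer and Sohn: once the model is centered at a single global tilt, a repulsive spectral outlier contributes a rank-one term of favorable sign, and only the bulk of the spectrum has to be small. We apply it to an averaged form of the Bochner identity, and again to show that belief propagation has no spurious approximate fixed points. In the other direction, we prove that for every $\la>1$ and all large $d$ the mixing time is exponential in $n$.
\end{abstract}

\section{Introduction}

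This paper concerns Glauber dynamics for the hard-core model on a random $d$-regular graph. We show that its transition from fast to slow mixing takes place at a fugacity of constant order, uniformly in $d$.

For a graph $G=(V,E)$ on $n$ vertices and a \emph{fugacity} $\la>0$, the hard-core measure is
\[
\mu(x)=\frac{\la^{|x|}}{Z_G(\la)},\qquad x\subseteq V\text{ an independent set}.
\]
One step of Glauber dynamics picks a uniformly random vertex $u$ and removes it from $x$. If no neighbor of $u$ lies in $x$, it then inserts $u$ with probability $\la/(1+\la)$. The transition matrix is reversible and positive semi-definite. Its spectral gap controls the total variation mixing time from the worst initial state through (see \cite{LP})
\begin{equation}\label{eq:mix}
t_{\rm mix}(\eps)\le\Big\lceil\gap^{-1}\log\frac1{\eps\min_x\mu(x)}\Big\rceil .
\end{equation}

On general graphs of maximum degree $d$ the picture is governed by the tree uniqueness threshold $\la_c(d)\sim e/d$. Below it the dynamics mixes rapidly \cite{ALO,CLV}, and above it approximate sampling is hard \cite{Sly}. The hard instances are built from bipartite gadgets, and random regular graphs were expected to behave much better. Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ} confirmed this. They proved rapid mixing when $\la(|\theta_{\min}|-1)<1$, where $\theta_{\min}$ is the least adjacency eigenvalue. For a uniformly random $d$-regular graph $G\sim\Greg$ this means
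\begin{equation}\label{eq:old}
\la<\frac1{2\sqrt{d-1}-1}.
\end{equation}
G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS} later gave a short proof, and to our knowledge \eqref{eq:old} is the best range available. The natural equilibrium obstruction is the reconstruction threshold, which lies at $(\log d)^{2+o(1)}$ \cite{BST}. The location of the mixing threshold was thus open by a power of $d$. Our main result removes the dependence on $d$ from \eqref{eq:old}.

\begin{theorem}\label{thm:main}
There is an absolute constant $\la_0>0$ with the following property. Fix $d\ge3$ and let $G\sim\Greg$. With probability $1-o(1)$ as $n\to\infty$, simultaneously for all $0<\la\le\la_0$,
\[
\gap\ge\frac1{4n}.
\]
In particular, $t_{\rm mix}(\eps)=O\big(n^2\log(2/\la)+n\log(1/\eps)\big)$.
\end{theorem}

The order $1/n$ of the gap is optimal, and Proposition~\ref{prop:slow} below shows that $\la_0$ cannot exceed $1$. We note two limitations. Our $\la_0$ is small and we have not optimized it, so the value of the threshold between $\la_0$ and $1$ remains open. Also, our bound on the mixing time is $O(n^2)$, while \cite{CCCYZ} obtain $O(n\log n)$ in the smaller range \eqref{eq:old}.

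\subsection{Sampling and counting}

On the $d$-regular tree, the occupation probability at fugacity $\la\ge d^{-1/2}$ is $(1+o_d(1))\log(\la d)/d$. Passing from \eqref{eq:old} to constant fugacity therefore doubles the density, to $(1+o_d(1))\log d/d$. This is half of the independence ratio, and it is the density beyond which independent sets in sparse random graphs shatter \cite{CE}. Since Theorem~\ref{thm:main} holds for all smaller fugacities at once, it also yields a counting algorithm.

\begin{corollary}\label{cor:count}
Fix $d\ge3$ and $0<\la\le\la_0$. There is a randomized algorithm such that, for a $1-o(1)$ fraction of the $d$-regular graphs $G$ and every $\eps\in(0,1)$, it returns $Z_G(\la)$ up to a factor $1\pm\eps$ with probability at least $3/4$, in time polynomial in $n$ and $1/\eps$.
\end{corollary}

\subsection{Exponential lower bounds on the mixing time}

The constant order in Theorem~\ref{thm:main} is the correct one. In particular, mixing from the worst initial state fails well before the reconstruction threshold.

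\begin{proposition}\label{prop:slow}
For every $\la>1$ there are $c,d_1>0$ such that the following holds for fixed $d\ge d_1$. With probability $1-o(1)$ over $G\sim\Greg$, we have $t_{\rm mix}(1/4)\ge\exp(cn\log d/d)$.
\end{proposition}

The bottleneck surrounds an independent set of nearly maximum size. Such a set is far from typical for $\mu$. It plays the role of the gapped states used by Sellke \cite{Sel}, and by Mikulincer and Sohn \cite{MS}, for Ising models.

\subsection{Components of the proof}

\subsubsection{The negative outlier}

Mikulincer and Sohn \cite{MS} study Ising models with one large repulsive eigenvalue. They center the model at a single tilt, found from a scalar fixed point equation, and show that the covariance is then close to that of a Gaussian: a diagonal matrix minus a rank-one matrix. The outlier only suppresses fluctuations, and the temperature threshold is set by the bulk of the spectrum.

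The hard-core model is an anti-ferromagnet at zero temperature, and the same idea gives the following heuristic. The global tilt is the solution $R_\star$ of
\begin{equation}\label{eq:Rstar}
R_\star=\la(1+R_\star)^{-(d-1)},
\end{equation}
which is about $\log d/d$ for constant $\la$. Gaussian approximation around it suggests the covariance $R_\star(I+R_\star A)^{-1}$, where $A$ is the adjacency matrix. The matrix $R_\star A$ has one repulsive outlier of size $\log d$, and a bulk of size only $\log d/\sqrt d$. So the relevant quantity should be $R_\star\sqrt d$, and not the quantity $\la\sqrt d$ behind \eqref{eq:old}. The estimates of \cite{MS} do not apply to hard constraints, and we implement the heuristic by other means.

\subsubsection{Averaging the Bochner identity}

The Bochner identity reduces the gap to a lower bound on a quadratic form. Its matrix is $\la A$, restricted to the vertices that can be added to the current configuration. The proof of \eqref{eq:old} in \cite{GJMPPS} discards a sum of squares from this identity. We use the squares to replace the indicator that $u$ can be added by its average over the neighbors of $u$. This produces a matrix $D^{1/2}AD^{1/2}$, where $D$ is diagonal and depends on the configuration, and typically $D_u\le d^{-2/3}$. On such vertices we drop the outlier and bound the bulk. The remaining vertices, which we call \emph{exposed}, are harmless as long as there are few of them, because small subsets of $G$ are sparse.

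\subsubsection{Ruling out metastable states}

It remains to treat configurations with many exposed vertices. Showing that they are rare would not be enough. We show that a function supported on them has a Dirichlet form of order $n$. Otherwise its square defines a measure that is locally a Gibbs measure, and a sample from it yields an approximate fixed point of belief propagation on $G$. We prove that every approximate fixed point is close to the constant $R_\star$. Here we separate the outlier a second time, and we also use an edge-distribution property of $\Greg$ that is stronger than its spectral gap.

\subsection{Further related literature and discussion}

The identity in Lemma~\ref{lem:bochner} is due to Boudou, Caputo, Dai Pra and Posta \cite{BCDP} and Kondratiev, Kuna and Ohlerich \cite{KKO}, and was applied to random regular graphs in \cite{GJMPPS}. Chen and Liu \cite{CL} use spectral estimates on stars in graphs of girth five, which for the hard-core model apply in the uniqueness regime. On trees, a degree-free bound at constant fugacity was proved by Efthymiou, Hayes, \v Stefankovi\v c and Vigoda \cite{EHSV}. For Ising models, Guo, Spielman and Zhang \cite{GSZ} obtained a gap under a one-sided spectral condition. Applied to anti-ferromagnets, it too is a condition on the least adjacency eigenvalue.

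Relating Glauber dynamics to belief propagation goes back to \cite{EHSVY}, in the uniqueness regime. The fact that a measure with small Dirichlet form is locally a Gibbs measure underlies the work of Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW} on locally stationary distributions, and Shriver \cite{Shr} takes a related view on trees. The first moment computation in Proposition~\ref{prop:slow} is of the type used by Coja-Oghlan and Efthymiou \cite{CE}.

\paragraph{Organization} Section~\ref{sec:main} proves Theorem~\ref{thm:main}, assuming an estimate on configurations with many exposed vertices. Section~\ref{sec:hardy} derives that estimate from a stability theorem for belief propagation, which is proved in Section~\ref{sec:bp}. Section~\ref{sec:slow} proves Proposition~\ref{prop:slow}, and Section~\ref{sec:rest} collects the remaining proofs.

\paragraph{Notation} We write $N(u)$ for the neighbors of $u$ and $N[u]=N(u)\cup\{u\}$. Sums over $u\sim v$ run over ordered pairs unless one of the two vertices is fixed. We abbreviate $x\cup\{u\}$ and $x\setminus\{u\}$ by $x+u$ and $x-u$, and we set $B=A-\frac dn\one\one^{\mathsf T}$. In Sections~\ref{sec:main}--\ref{sec:bp}, $\E$ is expectation under $\mu$. The letter $C$ denotes absolute constants. The letter $K$ denotes constants that may depend on $d$, but not on $n$ or $\la$. Both may change from line to line.

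\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The randomness of the graph enters only through the next lemma, which is proved in Section~\ref{sec:rest}.

\begin{lemma}\label{lem:graph}
For fixed $d\ge3$, with probability $1-o(1)$, the graph $G\sim\Greg$ satisfies
\begin{itemize}
\item[\rm(G1)] $\|B\|_{\rm op}\le3\sqrt d$.
\end{itemize}
If $d$ exceeds an absolute constant, then with probability $1-o(1)$ it also satisfies the following.
\begin{itemize}
\item[\rm(G2)] Every set $S$ with $|S|\le n/d^3$ spans at most $2|S|$ edges.
\item[\rm(G3)] For all nonempty $U\subseteq W\subseteq V$, \ $\langle\one_U,B\one_W\rangle\ge-16|W|\sqrt{\frac{d|U|}n\log\frac{en}{|W|}}$.
\item[\rm(G4)] No set of at most $9$ vertices spans more edges than it has vertices. For all but $\sqrt n$ vertices, the ball of radius $\log\log n$ induces a tree.
\end{itemize}
\end{lemma}

\subsection{From the spectral gap to an interaction form}

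Let $a_u(x)=\one\{x\cap N[u]=\emptyset\}$, and write $\nabla_uf(x)=f(x+u)-f(x)$ when $a_u(x)=1$. The transition matrix equals $I+\cL/((1+\la)n)$, where
\[
\cL f(x)=\la\sum_ua_u(x)\nabla_uf(x)-\sum_{u\in x}\nabla_uf(x-u),\qquad
\cE(f):=-\E[f\cL f]=\la\sum_u\E\big[a_u(\nabla_uf)^2\big].
\]
Fix $f$, write $g_u=\nabla_uf$ and $\cE=\cE(f)$, and define
\[
\cH=\la^2\sum_u\sum_{w\notin N[u]}\E\big[a_ua_w(\nabla_wg_u)^2\big],\qquad
\cQ=\la^2\sum_{u\sim v}\E[a_ua_vg_ug_v].
\]

\begin{lemma}[\cite{BCDP,KKO}]\label{lem:bochner}
$\E[(\cL f)^2]=(1+\la)\cE+\cH+\cQ$.
\end{lemma}

For completeness we recall the proof in Section~\ref{sec:rest}. We will show that for every $f$,
\begin{equation}\label{eq:goal}
\cQ\ge-\tfrac12(\cE+\cH).
\end{equation}
Then $\E[(\cL f)^2]\ge\frac12\cE(f)$, so every nonzero eigenvalue of $-\cL$ is at least $\frac12$, and $\gap\ge1/(4n)$. The bound on the mixing time follows from \eqref{eq:mix} and $\min\mu\ge(\la/2)^n$.

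If $\la\le1/(6\sqrt d)$, then \eqref{eq:goal} is immediate, since $A\succeq-3\sqrt d\,I$ by (G1). Let $d_0$ be a large absolute constant, and then take $\la_0\le1/(6\sqrt{d_0})$ sufficiently small. From now until the end of Section~\ref{sec:bp} we may assume that
\[
d\ge d_0,\qquad\frac1{6\sqrt d}\le\la\le\la_0,\qquad\text{(G1)--(G4) hold},\qquad n\text{ is large in terms of }d.
\]
Equation \eqref{eq:Rstar} reads $(d-1)\log(1+R_\star)=\log(\la/R_\star)$. The left side increases in $R_\star$ and the right side decreases. Comparing them at $0.4\log d/d$ and at $\log d/d$ shows that $R_\star$ lies between these values. With $\rho:=R_\star/(1+R_\star)=\la(1+R_\star)^{-d}$, it follows that
\begin{equation}\label{eq:sizes}
dR_\star,\quad d\rho,\quad\log(\la/\rho)\ \in\ \big[\tfrac13\log d,\ \log d\big].
\end{equation}

\subsection{Averaging over stars}

Let $\pi$ be the law of a random subset $y$ of a $k$-element set, containing each element independently with probability $\la/(1+\la)$. Put $\cE_\pi(g)=\la\sum_w\pi\big(\one\{w\notin y\}(\nabla_wg)^2\big)$.

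\begin{lemma}\label{lem:star}
For every $g$ we have $\Var_\pi(g)\le\cE_\pi(g)$, and
\begin{align}
\la k\,\pi(\emptyset)g(\emptyset)^2&\le2\cE_\pi(g)+2\pi(g^2),\label{eq:star1}\\
(1+\la k)\,\pi(\emptyset)\big(g(\emptyset)-\pi(g)\big)^2&\le5\cE_\pi(g).\label{eq:star2}
\end{align}
\end{lemma}

\begin{proof}
The first claim is the Efron--Stein inequality. For \eqref{eq:star1}, multiply $g(\emptyset)^2\le2(\nabla_wg(\emptyset))^2+2g(\{w\})^2$ by $\la\pi(\emptyset)=\pi(\{w\})$ and sum over $w$. For \eqref{eq:star2}, apply \eqref{eq:star1} to $g-\pi(g)$ and add $\pi(\emptyset)(g(\emptyset)-\pi(g))^2\le\Var_\pi(g)$.
\end{proof}

Let $Y$ be the set of vertices that lie on a cycle of length $3$ or $4$. We first dispose of the part $\cQ_Y$ of $\cQ$ in which $u$ or $v$ belongs to $Y$.

\begin{lemma}\label{lem:cycles}
$|\cQ_Y|\le C\sqrt\la\,(\cE+\cH)$.
\end{lemma}

\begin{proof}
By (G4), a vertex of $Y$ has at most two neighbors in $Y$, and any other vertex has at most one. Edges inside $Y$ thus contribute at most $2\la\cE$. For $u\in Y$, the set $L_u=N(u)\setminus Y$ is independent, and these sets are pairwise disjoint. With $m_u=\sum_{v\in L_u}a_v$,
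\begin{equation}\label{eq:amgm}
2\la^2a_u|g_u|\sum_{v\in L_u}a_v|g_v|\le\la^{3/2}a_ug_u^2+\la^{5/2}\sum_{v\in L_u}a_ua_vm_ug_v^2 .
\end{equation}
Fix $v\in L_u$. Condition on $x$ outside $L_u-v$, on the event $a_v=1$. Then $x\cap L_u$ has law $\pi$ on the $k$ vertices of $L_u-v$ that have no occupied neighbor. If $a_u=1$, then $x\cap L_u=\emptyset$ and $m_u=k+1$. So \eqref{eq:star1} gives
\[
\la\E[a_ua_vm_ug_v^2]\le3\E[a_vg_v^2]+2\la\sum_{w\notin N[v]}\E\big[a_va_w(\nabla_wg_v)^2\big].
\]
Summing \eqref{eq:amgm} over $u\in Y$ gives the bound $\sqrt\la\,(4\cE+2\cH)$.
\end{proof}

Call a neighbor $w$ of $u$ \emph{free for $u$} if $x\cap N(w)\subseteq\{u\}$. Let $\chi_{w\to u}(x)$ be the indicator of this event, and let $k_u=\sum_{w\sim u}\chi_{w\to u}$. If $u,w\notin x$, then $\chi_{w\to u}=a_w$. In particular, $k_u=\sum_{w\sim u}a_w$ when $a_u=1$. For $u\notin Y$ define
\[
D_u=\la\one\{u\notin x\}(1+\la)^{a_u-k_u},\qquad\hat g_u(x)=g_u(x\setminus N[u]),\qquad y_u=\sqrt{D_u}\,\hat g_u,\qquad z_u=D_u\hat g_u,
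\]
and set $D_u=y_u=z_u=0$ for $u\in Y$. For $u\notin Y$, the number $k_u$ is a function of $x\setminus N[u]$. Given $x\setminus N[u]$ and $u\notin x$, the event $a_u=1$ has probability $(1+\la)^{-k_u}$. Hence for every function $F\ge0$ of $x\setminus N[u]$,
\begin{equation}\label{eq:D}
\E[D_uF]\le2\la\E[a_uF].
\end{equation}
In particular, $\E\|y\|_2^2\le2\cE$.

\begin{proposition}\label{prop:avg}
We have
\begin{align}
\cQ&\ge\E\langle z,Az\rangle-C\sqrt\la\,(\cE+\cH),\label{eq:avg1}\\
\sum_{u\sim v}\E\big[D_uD_vy_u^2\big]&\le C\la\,(\cE+\cH).\label{eq:avg2}
\end{align}
\end{proposition}

\begin{proof}
All sums in this proof are over $u,v\notin Y$. Fix such an edge $uv$, so that $N[u]\cup N[v]$ induces a double star. Let $\cF$ be generated by $x$ outside the double star. Call the vertices of $N(u)-v$ that are free for $u$ the \emph{leaves} of $u$, and let $k_u'$ be their number. Define the leaves of $v$ and $k_v'$ in the same way. Both sets of leaves are $\cF$-measurable. Given $\cF$ and $u,v\notin x$, the occupied leaves of $u$ and of $v$ are independent, with laws $\pi_u,\pi_v$ of the type in Lemma~\ref{lem:star}.

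When $u,v\notin x$ we have $k_u=k_u'+a_v$ and $k_v=k_v'+a_u$. Therefore
\[
D_uD_v=\la^2\one\{u,v\notin x\}(1+\la)^{-k_u'-k_v'}=\la^2\one\{u,v\notin x\}\,\E[a_ua_v\mid\cF,\ u,v\notin x].
\]
Suppose that $\varphi$ depends only on $\cF$ and the leaves of $v$, and $\psi$ only on $\cF$ and the leaves of $u$. By conditional independence,
\begin{equation}\label{eq:swap}
\E[D_uD_v\,\varphi\psi]=\la^2\E\big[a_ua_v\,\pi_v(\varphi)\,\pi_u(\psi)\big].
\end{equation}
This applies to $\varphi=\hat g_u$ and $\psi=\hat g_v$. On the event $a_ua_v=1$, put $\delta_{uv}=g_u-\pi_v(\hat g_u)$. Also let
\[
\cH_{uv}=\la^2\sum_{w\in N(v)-u}\E\big[a_ua_w(\nabla_wg_u)^2\big]=\la\E\big[a_u\cE_{\pi_v}(\hat g_u)\big].
\]
Since $u$ lies on no cycle of length at most $4$, we have $\sum_{u\sim v}\cH_{uv}\le\cH$. Applying Lemma~\ref{lem:star} given $\cF$ and $a_u=1$,
\begin{equation}\label{eq:delta}
\la\E\big[(1+\la k_v')a_ua_v\delta_{uv}^2\big]\le5\cH_{uv},\qquad\la\E\big[a_u\Var_{\pi_v}(\hat g_u)\big]\le\cH_{uv}.
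\end{equation}

By \eqref{eq:swap},
\[
\cQ-\cQ_Y-\E\langle z,Az\rangle=\la^2\sum_{u\sim v}\E\big[a_ua_v(\delta_{uv}g_v+g_u\delta_{vu}-\delta_{uv}\delta_{vu})\big].
\]
On the event $a_ua_v=1$ we have $\la k_v\le1+\la k_v'$ and $k_v=\sum_{w\sim v}a_w$. So Cauchy--Schwarz and \eqref{eq:delta} give
\[
\la^2\sum_{u\sim v}\E\big[a_ua_v|\delta_{uv}g_v|\big]
\le\Big(\la^2\sum_{u\sim v}\E[k_va_ua_v\delta_{uv}^2]\Big)^{1/2}\Big(\la^2\sum_{u\sim v}\E\Big[\frac{a_ua_vg_v^2}{k_v}\Big]\Big)^{1/2}\le\sqrt{5\la\cH\cE}.
\]
The term $g_u\delta_{vu}$ is symmetric to this one. The term $\delta_{uv}\delta_{vu}$ contributes at most $5\la\cH$ by \eqref{eq:delta}. Together with Lemma~\ref{lem:cycles}, this proves \eqref{eq:avg1}.

For \eqref{eq:avg2}, note that $y_u^2\le2\la(1+\la)^{-k_u'}\hat g_u^2$. On the event $a_ua_v=1$ we have $\pi_v(\hat g_u^2)\le2g_u^2+2\delta_{uv}^2+\Var_{\pi_v}(\hat g_u)$. By \eqref{eq:swap} and \eqref{eq:delta},
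\[
\E[D_uD_vy_u^2]\le4\la^3\E\big[a_ua_v(1+\la)^{1-k_u}g_u^2\big]+C\la^2\cH_{uv}.
\]
When $a_u=1$, we have $\sum_{v\sim u}a_v(1+\la)^{1-k_u}\le2k_u(1+\la)^{-k_u}\le2/\la$. Summing over $u\sim v$ completes the proof.
\end{proof}

\subsection{Separating the outlier}

Call a vertex $u$ \emph{exposed} in $x$ if $k_u(x)<0.8\,dR_\star/\la$, and let $X(x)$ be the set of exposed vertices. We have $\log(1+\la)\ge0.9\la$, and $e^{-dR_\star}\le R_\star/\la$ by \eqref{eq:Rstar}. So a vertex that is not exposed satisfies
\begin{equation}\label{eq:smallD}
D_u\le2\la e^{-0.72\,dR_\star}\le2R_\star^{0.72}\le d^{-2/3}.
\end{equation}
The following estimate is proved in Section~\ref{sec:hardy}.

\begin{proposition}\label{prop:hardy}
Let $\cB=\{x:|X(x)|>n/(2d^5)\}$. For every function $h$,
\[
\E[\one_\cB h^2]\le\frac Kn\big(\cE(h)+\E[h^2]\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
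We bound $\langle z,Az\rangle$ from below, according to the size of $X=X(x)$.

Suppose first that $|X|\le n/d^5$, and let $z'=z\one_{V\setminus X}$. By (G1) and \eqref{eq:smallD},
\[
\langle z',Az'\rangle=\frac dn\langle\one,z'\rangle^2+\langle z',Bz'\rangle\ge-3d^{-1/6}\|y\|_2^2 .
\]
The edges that meet $X$ lie inside a set of at most $n/d^3$ vertices. By (G2) and Hall's theorem, they can be oriented with all out-degrees at most $2$. For an edge oriented from $v$ to $u$, we use
\[
2|z_uz_v|\le\sqrt\la\,y_v^2+\la^{-1/2}D_uD_vy_u^2 .
\]
Altogether,
\[
\langle z,Az\rangle\ge-\big(3d^{-1/6}+2\sqrt\la\big)\|y\|_2^2-\la^{-1/2}\sum_{u\sim v}D_uD_vy_u^2 .
\]
By \eqref{eq:D} and \eqref{eq:avg2}, these configurations contribute at least $-(6d^{-1/6}+C\sqrt\la)(\cE+\cH)$ to $\E\langle z,Az\rangle$.

Suppose next that $|X|>n/d^5$. Here we use only $|\langle z,Az\rangle|\le d\|y\|_2^2$. Deleting $N[u]$ from $x$ changes $|X|$ by at most $2d^3$, so $x\setminus N[u]\in\cB$ for every $u$. Let $h_u=a_ug_u$, extended by zero. By \eqref{eq:D},
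\[
\E\big[\one\{|X|>n/d^5\}\,y_u^2\big]\le2\la\E[\one_\cB h_u^2].
\]
Inserting $w\notin N[u]$ does not change $a_u$, and inserting $w\in N[u]$ sets $h_u$ to zero. Hence
\[
\la\sum_u\cE(h_u)\le\cH+\la(d+1)\cE,\qquad\la\sum_u\E[h_u^2]=\cE .
\]
By Proposition~\ref{prop:hardy}, these configurations contribute at least $-\frac Kn(\cE+\cH)$.

Combining the two cases with \eqref{eq:avg1} gives
\[
\cQ\ge-\big(6d^{-1/6}+C\sqrt\la+K/n\big)(\cE+\cH),
\]
which implies \eqref{eq:goal}.
\end{proof}

\section{Configurations with many exposed vertices}\label{sec:hardy}

In this section we prove Proposition~\ref{prop:hardy}. A \emph{message vector} $R$ assigns a number $R_{u\to v}\in[0,\la]$ to each directed edge. The belief propagation map is
\[
(\mathrm{BP}R)_{u\to v}=\la\prod_{w\in N(u)-v}(1+R_{w\to u})^{-1},
\]
and the constant vector $R_\star$ is a fixed point. We rely on the following stability result, which is proved in Section~\ref{sec:bp}.

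\begin{theorem}\label{thm:bp}
Every message vector $R$ satisfies $\|\mathrm{BP}R-R_\star\|_2^2\le K\|\mathrm{BP}R-R\|_1$.
\end{theorem}

\begin{lemma}\label{lem:meta}
There is $\eta=\eta(d)>0$ such that every $h$ supported on $\{|X|\ge n/(4d^5)\}$ satisfies $\cE(h)\ge\eta n\E[h^2]$.
\end{lemma}

\begin{proof}
Suppose that $\E[h^2]=1$ and $\cE(h)\le\eta n$, and let $\nu=h^2\mu$. We will choose a large integer $J$, and then a small $\eta$, both depending only on $d$. We show that $\E_\nu|X|<n/(4d^5)$, which contradicts the assumption on the support.

\medskip\noindent\textbf{Step 1 - The measure $\nu$ is locally a Gibbs measure:}
Let $\Lambda_u$ be the ball of radius $J+1$ around $u$, and let $\nu_u=\E[h^2\mid x\setminus\Lambda_u]\,\mu$. Under $\nu_u$, the conditional law on any subset of $\Lambda_u$, given the rest, is the same as under $\mu$. Let $x\sim\mu$, and let $x'$ be obtained from $x$ by resampling $\Lambda_u$. Then
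\[
\|\nu-\nu_u\|_{\rm TV}^2\le\big(\tfrac12\E|h(x)^2-h(x')^2|\big)^2\le\E\big[(h(x)-h(x'))^2\big]\le K_J\sum_{w\in\Lambda_u}\la\E\big[a_w(\nabla_wh)^2\big].
\]
The last step is the Poincar\'e inequality on a graph of bounded size, and $K_J$ depends only on $d$ and $J$. Call $u$ \emph{good} if its ball of radius $J+2$ induces a tree. By the last display and (G4),
\begin{equation}\label{eq:tv}
\eps:=\frac1n\sum_u\Big(\|\nu-\nu_u\|_{\rm TV}+\one\{u\text{ is not good}\}\Big)\le K_J\sqrt\eta+n^{-1/2}.
\end{equation}

\medskip\noindent\textbf{Step 2 - An approximate fixed point:}
Define message vectors $R^j=R^j(x)$ by $R^1_{u\to v}=\la\chi_{u\to v}$ and $R^{j+1}=\mathrm{BP}R^j$. Fix a good vertex $u$ and a neighbor $v$. Let $\mathcal G_j$ be generated by all spins, except those reached from $u$ by a path of length less than $j$ that avoids $v$. These $\sigma$-algebras decrease in $j$, and they contain the event $v\notin x$. On this event, the usual tree recursion gives
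\[
\nu_u(u\in x\mid\mathcal G_j)=\frac{R^j_{u\to v}}{1+R^j_{u\to v}},\qquad1\le j\le J+1 .
\]
The left side is a reverse martingale in $[0,1]$, and $t\mapsto t/(1+t)$ has derivative at least $\frac14$ on $[0,1]$. Hence
\[
\sum_{j\le J}\E_{\nu_u}\big[\one\{v\notin x\}(R^{j+1}_{u\to v}-R^j_{u\to v})^2\big]\le16 .
\]
These messages do not depend on the spin at $v$. Given all other spins, $v\notin x$ has $\nu_u$-probability at least $\frac12$. So we may drop the indicator at the cost of a factor $2$. Sum over all directed edges, and pass from $\nu_u$ to $\nu$ using \eqref{eq:tv}. We find $j\le J$ such that $\E_\nu\|R^{j+1}-R^j\|_2^2\le dn(32/J+\eps)$, and hence
\[
\E_\nu\|R^{j+1}-R^j\|_1\le dn\sqrt{32/J+\eps}.
\]
Let $M_u=\sum_{v\sim u}R^{j+1}_{v\to u}$. If $M_u<0.9\,dR_\star$, then the edges into $u$ contribute at least $0.01\,dR_\star^2$ to $\|R^{j+1}-R_\star\|_2^2$. So Theorem~\ref{thm:bp} yields
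\begin{equation}\label{eq:fewlow}
\frac1n\sum_u\nu(M_u<0.9\,dR_\star)\le K\sqrt{32/J+\eps},
\end{equation}
with $K$ independent of $J$.

\medskip\noindent\textbf{Step 3 - Few vertices are exposed:}
Let $u$ be good. Under $\nu_u$, condition on all spins at distance at least $j+2$ from $u$. This determines the messages $R^{j+1}_{v\to u}$. If $N[u]$ were deleted from the graph, the variables $(\chi_{v\to u})_{v\sim u}$ would be independent, with means
\[
\prod_{w\in N(v)-u}(1+R^j_{w\to v})^{-1}=R^{j+1}_{v\to u}/\la .
\]
Restoring $N[u]$ reweights this law by $\la+(1+\la)^{k_u}$, which increases in $k_u$. So $k_u$ stochastically dominates a sum of independent Bernoulli variables with mean $M_u/\la$. By the Chernoff bound and \eqref{eq:sizes},
\[
\nu_u\big(u\in X,\ M_u\ge0.9\,dR_\star\big)\le\exp\Big(-\frac{dR_\star}{180\la}\Big)\le d^{-6},
\]
because $\la_0$ is small. With \eqref{eq:tv} and \eqref{eq:fewlow}, we obtain
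\[
\frac1n\E_\nu|X|\le d^{-6}+\eps+K\sqrt{32/J+\eps}.
\]
This is less than $1/(4d^5)$ if we take $J$ large, then $\eta$ small, and then $n$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hardy}]
Let $\psi=\min\{1,(4d^5|X|/n-1)_+\}$. It equals $1$ on $\cB$, and $\psi h$ satisfies the support condition of Lemma~\ref{lem:meta}. Inserting one vertex changes $\psi$ by at most $K/n$. Since $\nabla_u(\psi h)(x)=\psi(x+u)\nabla_uh(x)+h(x)\nabla_u\psi(x)$, we get
\[
\eta n\E[\one_\cB h^2]\le\eta n\E[\psi^2h^2]\le\cE(\psi h)\le2\cE(h)+\frac Kn\E[h^2].\qedhere
\]
\end{proof}

\section{Stability of belief propagation}\label{sec:bp}

In this section we prove Theorem~\ref{thm:bp}. The main step says that, around the global tilt, the entropy dominates the interaction on the whole range of possible marginals. For $q\in(-\rho,\la]^V$, define
\[
\cS(q)=\sum_uq_u\log(1+q_u/\rho).
\]
Every summand is nonnegative. The function $t\mapsto\log(1+t)/t$ is decreasing, so \eqref{eq:sizes} gives
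\begin{equation}\label{eq:l2}
\|q\|_2^2\le\frac{3\la}{\log d}\,\cS(q).
\end{equation}

\subsection{Entropy dominates the interaction}

\begin{proposition}\label{prop:convex}
For all $q\in(-\rho,\la]^V$, we have $\langle q,Aq\rangle\ge-C\sqrt\la\,\cS(q)$.
\end{proposition}

\begin{proof}
Split $q=q'+q''$, where $q''_u=q_u\one\{q_u>\rho\}$. Then
\begin{equation}\label{eq:split}
\langle q,Aq\rangle=\frac dn\langle\one,q\rangle^2+\langle q',B(q'+2q'')\rangle+\langle q'',Bq''\rangle .
\end{equation}
The entries of $q'$ are at most $\rho$, so $\|q'\|_2^2\le2\rho\,\cS(q)$. By (G1), \eqref{eq:l2} and $d\rho\le\log d$, the middle term is at most $6\sqrt d\,\|q'\|_2\|q\|_2\le15\sqrt\la\,\cS(q)$ in absolute value.

For the last term, assume that $q''\neq0$ and decompose it into level sets. Let $U_s=\{u:q''_u>s\}$ and $w(s)=|U_s|/n$, so that $q''=\int_0^\la\one_{U_s}\,ds$. The sets $U_s$ are nested, and (G3) gives
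\begin{equation}\label{eq:layers}
\langle q'',Bq''\rangle\ge-32n\sqrt d\,I_1I_2,\qquad I_1=\int_0^\la\sqrt w\,ds,\qquad I_2=\int_0^\la w\sqrt{\log(e/w)}\,ds .
\end{equation}
Put $\Sigma=\cS(q'')/n$, $\sigma=\int_0^\la w\,ds=\|q''\|_1/n$ and $\ell(s)=\log(2+s/\rho)$. The nonzero entries of $q''$ exceed $\rho$, so
\[
\sigma\le2\Sigma,\qquad\int_0^\la w\ell\,ds\le2\Sigma .
\]
Splitting the range at $\sqrt{\la\rho}$ and using \eqref{eq:sizes} shows that $\int_0^\la ds/\ell\le C\la/\log d$. By Cauchy--Schwarz,
\[
I_1^2\le\frac{C\la}{\log d}\,\Sigma .
\]
To bound $I_2$, we use $w\log(e/w)\le w\log(1/m)+m$, which holds for every $m>0$. Take $m(s)=\frac\sigma\rho(2+s/\rho)^{-2}$, whose integral is at most $\sigma$. Then
\[
I_2^2\le\sigma\int_0^\la w\log(e/w)\,ds\le\sigma\big(\sigma\log(\rho/\sigma)+4\Sigma+\sigma\big)\le C(\rho+\sigma)\Sigma,
\]
where we used $\sigma\log(\rho/\sigma)\le\rho$ and $\sigma\le2\Sigma$. Substituting into \eqref{eq:layers},
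\begin{equation}\label{eq:hi}
\langle q'',Bq''\rangle\ge-C\sqrt\la\,\sqrt{1+\sigma/\rho}\ \cS(q'').
\end{equation}

If $\sigma\le2\rho$, we drop the first term of \eqref{eq:split} and are done. If $\sigma>2\rho$, then the outlier absorbs \eqref{eq:hi}. Indeed, $\cS(q'')\le2n\sigma\log d$ and $\log d\le3d\rho$, so the right side of \eqref{eq:hi} is at least $-C\sqrt\la\,dn\sigma^2$. On the other hand,
\[
\frac dn\langle\one,q\rangle^2\ge dn(\sigma-\rho)^2\ge dn\sigma^2/4 .
\]
The sum of the two terms is nonnegative, because $\la_0$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bp}}

Let $R'=\mathrm{BP}R$ and $\xi=R-R'$, and define
\[
r_u=\la\prod_{v\sim u}(1+R_{v\to u})^{-1}\in(0,\la].
\]
Then $R_{u\to v}=r_u(1+R_{v\to u})+\xi_{u\to v}$. Solving the two equations that belong to one edge gives
\begin{equation}\label{eq:solve}
1+R_{v\to u}=\frac{1+r_v+r_v\xi_{u\to v}+\xi_{v\to u}}{1-r_ur_v}.
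\end{equation}
Write $\phi(t)=-\log(1-t)$. Taking logarithms in \eqref{eq:solve} and summing over $v\sim u$,
\[
\log(\la/r_u)=\sum_{v\sim u}\big[\log(1+r_v)+\phi(r_ur_v)\big]+e_u,\qquad\sum_u|e_u|\le C\|\xi\|_1 .
\]
For the constant vector $R_\star$, the same equation holds with $r\equiv\rho$ and $e\equiv0$. Let
\[
q_u=\log(1+r_u)-\log(1+\rho)\in(-\rho,\la].
\]
This number has the sign of $r_u-\rho$, and $|q_u|\le|r_u-\rho|\le2|q_u|$. Subtract the two equations, multiply by $q_u$, and sum over $u$:
\[
\sum_uq_u\log(r_u/\rho)+\langle q,Aq\rangle+\sum_{u\sim v}q_u\big[\phi(r_ur_v)-\phi(\rho^2)\big]=-\sum_uq_ue_u\le C\|\xi\|_1 .
\]
The first sum is at least $\cS(q)$. The second term is at least $-C\sqrt\la\,\cS(q)$ by Proposition~\ref{prop:convex}. In the third sum, $\phi(r_ur_v)-\phi(\rho r_v)$ has the sign of $q_u$, while $|\phi(\rho r_v)-\phi(\rho^2)|\le4\rho|q_v|$. So the third sum is at least $-4\rho d\|q\|_2^2\ge-12\la\cS(q)$, by \eqref{eq:l2}. Since $\la_0$ is small, we conclude that $\cS(q)\le C\|\xi\|_1$. By \eqref{eq:l2}, also $\|r-\rho\|_2^2\le C\|\xi\|_1$.

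Finally, comparing \eqref{eq:solve} with its version for $R_\star$ gives
\[
|R'_{v\to u}-R_\star|\le C\big(|r_u-\rho|+|r_v-\rho|+|\xi_{u\to v}|+|\xi_{v\to u}|\big).
\]
Square this and sum over the directed edges. Since $\|\xi\|_\infty\le1$, the theorem follows. \qed

\section{Slow mixing above fugacity one}\label{sec:slow}

We use two known results.
\begin{itemize}
\item (Frieze and \L uczak \cite{FL}.) For $\eps\in(0,1)$ and fixed $d\ge d(\eps)$, with probability $1-o(1)$ the independence number of $\Greg$ is within $\eps n/d$ of $\frac{2n}d(\log d-\log\log d+1-\log2)$.
\item (Davies, Jenssen, Perkins and Roberts \cite{DJPR}.) A triangle-free graph with $n$ vertices and maximum degree $d$ has at least $\exp\big((\frac12-o_d(1))\frac{\log^2d}dn\big)$ independent sets.
\end{itemize}
Here and in Section~\ref{sec:rest} we compute in the configuration model, in which $dn$ half-edges are matched uniformly at random. For fixed $d$, events of probability $1-o(1)$ transfer from this model to $\Greg$; see \cite[Chapter 9]{JLR}.

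\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Since $\la>1$, we may fix $\gamma$ with $\frac12<\gamma<\frac\la{1+\la}$. By the Chernoff bound, there is $\Delta\in(0,1)$ such that for all $m$,
\begin{equation}\label{eq:binom}
\sum_{i\le\gamma m}\binom mi\la^i\le e^{-\Delta m}(1+\la)^m .
\end{equation}
Put $\eps=\Delta/8$ and
\[
m=\Big\lceil\frac{2n}d\big(\log d-\log\log d+1-\log2-\eps\big)\Big\rceil,\qquad i_0=\lfloor\gamma m\rfloor .
\]
With probability $1-o(1)$, an independent set of size $m$ exists. A fixed set $I$ of size $m$ is independent with probability
\[
\prod_{i=0}^{dm-1}\frac{dn-dm-i}{dn-2i-1}\le\exp\Big(1-\frac{dm^2}{2n}\Big).
\]
So the expected number of independent sets of size $m$ is at most
\[
\exp\Big(1+m\log\frac{en}m-\frac{dm^2}{2n}\Big)\le e^{2\eps m}
\]
for large $d$ and $n$.

Let $Z_i(I)$ be the total weight $\sum\la^{|x|}$ of the independent sets $x$ with $|x\cap I|=i$. Given that $I$ is independent, the partners of its half-edges are sampled without replacement from the half-edges outside $I$. Hence a fixed $i$-subset of $I$ has no edge to a fixed set $T\subseteq V\setminus I$ with probability at most $e^{-di|T|/n}$. For $i\ge i_0$ and large $d$ we have $di/n\ge\log d$, because $\gamma>\frac12$. Summing over $T$,
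\[
\E\big[Z_i(I)\mid I\text{ is independent}\big]\le\binom mi\la^i(1+\la/d)^n\le e^{\eps m}\binom mi\la^i .
\]
By Markov's inequality, with probability $1-o(1)$,
\begin{equation}\label{eq:shell}
Z_i(I)\le e^{4\eps m}\binom mi\la^i\qquad\text{for all independent }I\text{ of size }m\text{ and all }i\ge i_0 .
\end{equation}

Fix such an $I$, and let $\mathcal A=\{x:|x\cap I|\ge i_0\}$. Counting only subsets of $I$ and using \eqref{eq:binom}, the weight of $\mathcal A$ is at least $\frac12(1+\la)^m$. The chain can leave $\mathcal A$ only from states with $|x\cap I|=i_0$. By \eqref{eq:binom} and \eqref{eq:shell}, these states have weight at most $e^{-\Delta m/2}(1+\la)^m$. So $\mathcal A$ has bottleneck ratio at most $2e^{-\Delta m/2}$.

By \eqref{eq:shell}, the weight of $\mathcal A$ is at most $\exp(O_\la(n\log d/d))$. By (G4), deleting $o(n)$ vertices makes $G$ triangle-free, so $Z_G(\la)\ge\exp(n\log^2d/(3d))$ for large $d$. Thus $\mu(\mathcal A)\le\frac12$. The bottleneck bound \cite[Chapter 7]{LP} now gives $t_{\rm mix}(1/4)\ge\frac18e^{\Delta m/2}$.
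\end{proof}

\section{Remaining proofs}\label{sec:rest}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Property (G1) follows from Friedman's theorem \cite{Fri}. It states that with probability $1-o(1)$, all nontrivial eigenvalues of $A$ are at most $2\sqrt{d-1}+o(1)$ in absolute value.

Property (G4) is a standard first moment bound. The expected number of sets of at most $9$ vertices with more edges than vertices is $O_d(1/n)$. The expected number of vertices whose ball of radius $\log\log n$ is not a tree is polylogarithmic in $n$.

For (G2), the probability that some set of size $s\le n/d^3$ spans $2s$ or more edges is at most
\[
\binom ns\binom{ds}{2s}\Big(\frac{2s}n\Big)^{2s}\le\Big(\frac{e^3d^2s}n\Big)^s .
\]
For large $d$, the sum of these bounds over $1\le s\le n/d^3$ is $o(1)$.

For (G3), fix $U\subseteq W$, and put $M=d|U||W|/n$ and $H=4|W|\log(en/|W|)$. Generate the matching by splitting the half-edges uniformly into two equal classes, and then choosing a uniform bijection between the classes. Let $U_1,U_2$ and $W_1,W_2$ count the half-edges of $U$ and of $W$ in each class. We use that a hypergeometric variable with mean $\bar m$ falls below $\bar m-\sqrt{2\bar mH}$ with probability at most $e^{-H}$ \cite[Theorem 2.10]{JLR}.

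Except with probability $4e^{-H}$, we have $U_i\ge d|U|/2-\sqrt{d|U|H}$ and $W_i\ge d|W|/2-\sqrt{d|W|H}$ for $i=1,2$. Given the classes, $\langle\one_U,A\one_W\rangle$ is the sum of two hypergeometric variables, with means $2U_1W_2/(dn)$ and $2U_2W_1/(dn)$. Since $M\le d|U|$, each mean lies in $[M/2-2\sqrt{MH},\,2M]$. Therefore, except with probability $6e^{-H}$ in total,
\[
\langle\one_U,A\one_W\rangle\ge M-8\sqrt{MH},
\]
which is (G3). There are at most $e^{2k\log(en/k)}$ pairs $U\subseteq W$ with $|W|=k$, and $k\log(en/k)\ge\log n$. The union bound is therefore at most $6/n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bochner}]
We have $\E[(\cL f)^2]=\la\sum_u\E[a_ug_u\nabla_u(-\cL f)]$. When $a_u(x)=1$, a direct computation using $\nabla_ug_v=\nabla_vg_u$ gives
\[
\nabla_u(-\cL f)(x)=g_u(x)+\la\sum_{v\in N[u]}a_vg_v(x)+\sum_{v\in x}\nabla_vg_u(x-v)-\la\sum_{v\notin N[u]}a_v\nabla_vg_u(x).
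\]
The first two terms contribute $(1+\la)\cE+\cQ$. For $v\notin N[u]$, the relation $\mu(x+v)=\la\mu(x)$ gives
\[
\E\big[\one\{v\in x\}\,a_ug_u(x)\nabla_vg_u(x-v)\big]=\la\E\big[a_ua_v\,g_u(x+v)\nabla_vg_u(x)\big].
\]
Hence the last two terms together contribute $\cH$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $\la_i=\la(1-1/n)^i$ for $i\ge1$, and stop at the first index $\ell$ with $\la_\ell\le\eps/(4n)$. Then $\ell=O(n\log(n/\eps))$ and $1\le Z_G(\la_\ell)\le e^{\eps/4}$. Each step replaces a fugacity $\la'$ by $(1-1/n)\la'$. The ratio $Z_G((1-1/n)\la')/Z_G(\la')$ is the expectation, at fugacity $\la'$, of the variable $(1-1/n)^{|x|}\in[\frac14,1]$. By Theorem~\ref{thm:main}, each of these ratios can be estimated to relative error $\eps/(4\ell)$, with failure probability at most $1/(4\ell)$, in polynomial time. The reciprocal of the product of the estimates approximates $Z_G(\la)$ as required.
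\end{proof}

\end{document}
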